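\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\bA}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
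\newcommand{\fq}{\mathfrak q}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\bas}{\mathrm{bas}}
\newcommand{\non}{\mathrm{non}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\pr}{pr}

\title[Lang--Trotter exponents for Newton strata]{Lang--Trotter exponents for the Newton strata of Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The theorem of Elkies on supersingular primes has been extended to several Shimura curves. We ask which other Shimura varieties, and which other Newton polygons, can behave in the same way, and we study this question on average.

For a Shimura variety of Hodge type and dimension $d$, we bound the number of points of every Newton stratum over $\FF_q$, where $q=p^r$, $r$ is bounded and $p\to\infty$. The basic locus has $O(q^{d/2+\epsilon})$ points, and the exponent $d/2$ is attained for every such variety. The points that are not $\mu$-ordinary have density $O(p^{-1+\epsilon})$, unless a Shimura curve is a factor. In particular, the average number of basic primes is bounded when $d\geq 3$.

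The proof combines Kisin's description of the points modulo $p$ with an estimate for twisted orbital integrals, which we deduce from the simple connectedness of the Bruhat--Tits building.

MSC20 classifications: primary 11G18, 11G25, 14G35; secondary 11G10, 22E35.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The number of primes of basic reduction}

An elliptic curve over a number field with a real place has infinitely many supersingular primes \cite{Elkies1,Elkies2}. Li, Mantovan, Pries and Tang \cite{LMPT} proved an analogue for certain Jacobians of the curves $y^5=x(x-1)(x-t)$, with basic reduction in place of supersingular reduction. They point to the problem of finding the situations in which such primes are infinite in number. Further cases are due to Chen \cite{Chen1,Chen2} and Guo \cite{Guo}. In all of these, the abelian variety lies on a Shimura \emph{curve}.

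This paper shows that the restriction to curves reflects a change in the arithmetic. In the heuristic of Lang and Trotter, the chance that a given abelian variety has a given Newton polygon at $p$ is the proportion of points over $\FF_p$ which lie in that Newton stratum. This proportion is not determined by the codimension, because the degree of the stratum grows with $p$. We bound it for all Newton strata of all Shimura varieties of Hodge type.

The general result is Theorem~\ref{Tmain}. We first state it for the coarse moduli space $\cA_g$ of principally polarized abelian varieties. We view a symmetric Newton polygon as a convex function $\xi\colon[0,2g]\to[0,g]$.

\begin{theorem}\label{TSiegel}
The proportion of points of $\cA_g(\FF_p)$ whose Newton polygon lies on or above $\xi$ is $O_{g,\epsilon}(p^{-\kappa(\xi)+\epsilon})$, where
\[
\kappa(\xi)=\sum_{i=1}^g\min\{\,i/2,\ \lceil\xi(i)\rceil\,\}.
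\]
For $g\geq2$, the sum over $p$ of these proportions converges whenever the $p$-rank of $\xi$ is at most $g-2$.
\end{theorem}

Now let $\Sh$ be a Shimura variety of Hodge type, of dimension $d\geq1$ and any level. Let $K$ be a number field containing its reflex field. For a good prime $\fq\mid p$ of $K$, let $\delta^{\bas}_\fq$ be the number of basic points over the residue field of $\fq$, divided by $(N\fq)^d$. Define $\delta^{\non}_\fq$ in the same way from the points that are not $\mu$-ordinary. The terms used below are defined in Notation~\ref{Nmain}.

\begin{theorem}\label{Tintro}
Let $\epsilon>0$.
\begin{enumerate}
\item We have $\delta^{\bas}_\fq\ll (N\fq)^{-d/2+\epsilon}$. Hence $\sum_\fq\delta^{\bas}_\fq<\infty$ if $d\geq3$.
\item Suppose $K$ has a complex place. Then $\delta^{\bas}_\fq\gg (N\fq)^{-d/2}$ for infinitely many $\fq$. If moreover the level is torsion-free, then $\sum_\fq\delta^{\bas}_\fq=\infty$ if and only if $d=1$.
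\item If $\Sh$ has no curve factor, then $\delta^{\non}_\fq\ll p^{-1+\epsilon}$.
\end{enumerate}
\end{theorem}

Corollary~\ref{Caverage} turns this into a statement about families. For example, smooth plane quartics over $\QQ$ have on average $O(x^\epsilon)$ non-ordinary primes up to $x$, and a bounded number of primes of $p$-rank at most $1$. For elliptic curves, the average number of supersingular primes has order $\sqrt x/\log x$ \cite{FM}.

These results fall short of the questions about an individual abelian variety. We do not prove Elkies's theorem over totally imaginary fields, or the existence of ordinary primes, or that any particular abelian variety has finitely many basic primes. We prove a matching lower bound only for the basic stratum, and we do not treat forms of $\Sh$ over fields that do not contain the reflex field.

\subsection{Review of the case of elliptic curves}

By Deuring's theorem, the number of elliptic curves over $\FF_p$ with Frobenius trace $a$ is a class number of discriminant $a^2-4p$. Two facts determine the size of each Newton stratum:
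\begin{itemize}
\item[(i)] each trace occurs for $O(p^{1/2+\epsilon})$ curves;
\item[(ii)] there are $O(p^{1/2})$ traces, and for $p\geq5$ only one of them is divisible by $p$.
\end{itemize}
Divisibility by $p$ would normally have probability $1/p$. Here it has probability about $p^{-1/2}$, because the Hasse interval is shorter than $p$. The minimum in the definition of $\kappa(\xi)$ has the same origin.

\subsection{Strategy of the proof}

The analogue of (ii) is Proposition~\ref{Pclasses}. We use the fundamental characters as coordinates on conjugacy classes. The Newton point confines each coordinate to a fractional ideal, and we count lattice points.

The analogue of (i) is Proposition~\ref{Pisogeny}: each Frobenius conjugacy class occurs for $O(q^{d/2+\epsilon})$ points. This number is a global volume times a product of orbital integrals. The integral at $p$ is twisted, and singular classes cannot be discarded, since they can account for most of a small stratum. We need a bound for these integrals which loses no power of $p$.

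Such a bound is a statement about dimension. The trivial estimate bounds the dimension by that of a certain vector space $M_1/M_0$. This space carries a non-degenerate pairing, and we show that the tangent vectors which actually occur form an isotropic subspace (Proposition~\ref{Pisotropy}). To do so, we write the pairing as the sum of a cocycle along a closed path in the Bruhat--Tits building. This halves the dimension and gives the correct exponent.

\subsection{Related work}

\begin{remark}
The passage from point counts to orbital integrals is the method of Langlands and Kottwitz, which we use in the form given by Kisin \cite{Kisin}. Product formulas for the size of an isogeny class are due to Gekeler \cite{Gekeler} for elliptic curves. They are due to Achter, Altu\u{g}, Garcia and Gordon \cite{AAGG} for certain abelian varieties with commutative endomorphism ring. Shankar and Tsimerman \cite{ShTs} study isogeny classes for fixed $p$ and growing $r$. Proposition~\ref{Plower} extends Ihara's count of supersingular points on Shimura curves \cite{Ihara}.
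\end{remark}

\begin{remark}
Shin and Templier \cite{ShTe} bound orbital integrals uniformly in $p$, with exponents that are not sharp. The use of motivic integration for this purpose is due to Cluckers, Gordon and Halupczok \cite[Appendix B]{ShTe}. For regular semisimple elements, the dimension bound of Section~\ref{Sisotropy} corresponds to the dimension formula for Kottwitz--Viehmann varieties \cite{Chi}. Our pairing is modelled on the $2$-form of a conjugacy class \cite{AMM}. An isotropy statement for polygons in the affine Grassmannian appears in work of Goncharov and Shen \cite{GS}.
\end{remark}

\subsection{Table of Contents}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Newton strata and points modulo $p$}

In this section, we define the exponent of a Newton stratum and recall the description of the points of a Shimura variety over $\overline\FF_p$.

\subsection{The exponent of a Newton stratum}

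\begin{notation}\label{Nmain}
Let $(G,X)$ be a Shimura datum of Hodge type, with reflex field $E$. Let $U\subset G(\bA_f)$ be compact open, and let $\Sh$ be the corresponding variety, of dimension $d\geq1$. Write $Z$ for the center of $G$, put $\bar G=G/Z$, and let $G^{\rm sc}$ be the simply connected cover of $\bar G$.

The level is \emph{torsion-free} if the image of $U$ in $\bar G(\QQ_\ell)$ is torsion-free for some $\ell$. We say that $\Sh$ has a \emph{curve factor} if the symmetric domain of some $\QQ$-simple factor of $\bar G$ has dimension one.

Fix an integer $r_0\geq2$ and a compact open subgroup $\bar U=\prod_\ell\bar U_\ell$ of $\bar G(\bA_f)$ containing the image of $U$. Fix a large finite set of primes $\Sigma$, containing those up to $r_0$. For $\ell\notin\Sigma$ we require that $G$ is reductive over $\ZZ_\ell$, that $U=U^\ell G(\ZZ_\ell)$ and $\bar U_\ell=\bar G(\ZZ_\ell)$, and that the Killing form of $\Lie\bar G$ is unimodular at $\ell$. Implied constants depend only on these data and on $\epsilon$.

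For $p\notin\Sigma$, fix an embedding $\overline\QQ\hookrightarrow\overline\QQ_p$, and let $\cS$ be the special fiber of the canonical integral model at the induced prime of $E$. If $U$ is not small, this means the finite quotient of the model at a smaller level. The field $\FF_q$ always contains the residue field of this prime, and $q=p^r$ with $r\leq r_0$. Let $\breve\QQ_p$ be the completed maximal unramified extension of $\QQ_p$, with integers $\breve\ZZ_p$ and Frobenius $\sigma$.
\end{notation}

Let $\mu$ be the dominant minuscule cocharacter of the datum, normalized so that crystalline Frobenius elements lie in $G(\breve\ZZ_p)\mu(p)G(\breve\ZZ_p)$. Then $\sigma^r\mu=\mu$, and we put $\bar\mu=\frac1r\sum_{j<r}\sigma^j\mu$. Each point of $\cS$ has a dominant Newton cocharacter $\nu\leq\bar\mu$. The point is \emph{$\mu$-ordinary} if $\nu=\bar\mu$ and \emph{basic} if $\nu$ is central. Let $\cS^{\leq\nu}$ be the locus where the Newton cocharacter is at most $\nu$.

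Let $\alpha_i$ and $\omega_i$ be the simple roots and fundamental weights of $G^{\rm sc}$. The group $\Gal(\overline\QQ/\QQ)$ permutes the indices $i$. For an orbit $O$, put $\omega_O=\sum_{i\in O}\omega_i$. The sum of the fundamental weights is half the sum of the positive roots, so
\begin{equation}\label{Erho}
\sum_O\langle\omega_O,\mu\rangle=d/2 .
\end{equation}

\begin{definition}
The \emph{exponent} of $\nu$ is
\[
\kappa_r(\nu)=\sum_O\min\Bigl\{\,r\langle\omega_O,\mu\rangle,\ \sum_{i\in O}\bigl\lceil r\langle\omega_i,\bar\mu-\nu\rangle\bigr\rceil\Bigr\}.
\]
\end{definition}

\begin{example}\label{ESiegel}
For $\cA_g$, the orbits are the singletons $\{i\}$ with $1\leq i\leq g$. We have $\langle\omega_i,\mu\rangle=i/2$ and $\langle\omega_i,\mu-\nu\rangle=\xi(i)$, so $\kappa_1(\nu)=\kappa(\xi)$. For comparison, the codimension of the stratum is $\sum_{i\leq g}\lceil\xi(i)\rceil$ \cite{Oort}.
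\end{example}

\begin{lemma}\label{Lexponent}
\begin{enumerate}
\item If $\nu$ is basic, then $\kappa_r(\nu)=rd/2$.
\item If $\nu\neq\bar\mu$ and $\Sh$ has no curve factor, then $\kappa_r(\nu)\geq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Here $\langle\omega_i,\nu\rangle=0$, so each minimum is its first term. Apply \eqref{Erho}.

(2) Write $\bar\mu-\nu=\sum c_i\alpha_i^\vee$ with $c_i\geq0$. For a Weyl-invariant inner product, dominance of $\nu$ gives $0<(\bar\mu-\nu,\bar\mu-\nu)\leq(\bar\mu-\nu,\bar\mu)$. So some $i$ has $c_i>0$ and $\langle\alpha_i,\bar\mu\rangle>0$. Its orbit $O$ contains an index $j$ with $\langle\alpha_j,\mu\rangle=1$, and $\kappa_r(\nu)\geq\min\{1,\langle\omega_O,\mu\rangle\}$.

Complex conjugation acts on the Dynkin diagram by $-w_0$, where $w_0$ is the longest Weyl element. Hence $2\langle\omega_O,\mu\rangle=\langle\omega_O-w_0\omega_O,\mu\rangle$ is an integer. Also $\langle\omega_O,\mu\rangle\geq\langle\omega_j,\mu\rangle$, which is a diagonal entry of the inverse Cartan matrix. Such an entry exceeds $1/2$, except in type $A_1$. In type $A_1$, the integer $2\langle\omega_O,\mu\rangle$ is the dimension of the domain of the corresponding $\QQ$-simple factor, which is at least $2$ by hypothesis.
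\end{proof}

\subsection{Isogeny classes}

For $b\in G(\breve\QQ_p)$, put
\[
X(b)=\{g\in G(\breve\QQ_p)/G(\breve\ZZ_p)\mid g^{-1}b\sigma(g)\in G(\breve\ZZ_p)\mu(p)G(\breve\ZZ_p)\}.
\]

\begin{theorem}[{Kisin \cite[\S2.1, \S2.3, \S4.4]{Kisin}}]\label{TKisin}
The set $\cS(\overline\FF_p)$ is a disjoint union of isogeny classes, each of the form
\[
I(\QQ)\backslash\bigl(X(b)\times G(\bA_f^p)/U^p\bigr).
\]
The $q$-Frobenius acts through $\Phi=(b\sigma)^r$ on $X(b)$.

Each class has a Kottwitz triple $(\gamma_0,(\gamma_\ell)_{\ell\neq p},\delta)$. Here $\gamma_\ell$ and $\delta$ are the $\ell$-adic and crystalline Frobenius elements of a point over a sufficiently large finite field, and $\gamma_0\in G(\QQ)$ is stably conjugate to each $\gamma_\ell$ and to the norm of $\delta$. The group $I$ is an inner form of the centralizer of $\gamma_0$. Compatibly with this, $I_{\QQ_\ell}$ is the centralizer of $\gamma_\ell$ and $I_{\QQ_p}$ is the twisted centralizer of $\delta$. The group $I(\RR)$ is compact modulo scalars. At most $\#\ker^1(\QQ,I)$ classes have equivalent triples.
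\end{theorem}

\begin{definition}
Suppose $(x,g)$ represents a point of $\cS(\FF_q)$. Then some $\gamma\in I(\QQ)$ satisfies
\begin{equation}\label{Efixed}
\gamma x=\Phi x\quad\text{and}\quad\gamma gU^p=gU^p .
\end{equation}
Through the inner twisting, $\gamma$ defines a semisimple conjugacy class in $\bar G(\overline\QQ)$. We call it a \emph{Frobenius class} of the point. It need not be unique if $U$ is not small.
\end{definition}

The $\sigma^r$-linear map $\gamma^{-1}\Phi$ fixes $x$. By Lang's theorem, we can replace $b$ by a $\sigma$-conjugate $\delta$ so that $x$ is the trivial coset and $\gamma^{-1}\Phi=\sigma^r$. Then $\sigma^r$ commutes with $\delta\sigma$, and so
\begin{equation}\label{Enorm}
\delta\in G(\QQ_q)\cap G(\breve\ZZ_p)\mu(p)G(\breve\ZZ_p),\qquad\gamma=\delta\,\sigma(\delta)\cdots\sigma^{r-1}(\delta).
\end{equation}
The eigenvalues of $\gamma$ on $\Lie\bar G$ are algebraic numbers of bounded degree. They have absolute value $1$ at all places not dividing $p$, and valuation between $-r$ and $r$ at the places above $p$.

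We also use the following standard facts \cite{Kot84,Kot86,Sansuc}. For connected reductive groups $H/\QQ$ of bounded dimension, the sizes of $H^1(\QQ_v,H)$ and $\ker^1(\QQ,H)$ and the Tamagawa number $\tau(H)$ are bounded. By Minkowski's theorem, so are the orders of the finite subgroups of $H(\QQ)$.

\section{An isotropy statement in the building}\label{Sisotropy}

The goal of this section is the dimension bound in Corollary~\ref{Cdimension}.

\subsection{A pairing attached to an automorphism}

\begin{notation}\label{Nlocal}
Let $F$ be a complete discretely valued field, with valuation ring $\cO$ and uniformizer $t$. Let $L$ be a Lie algebra, free of finite rank over $\cO$, whose Killing form $\langle\,,\rangle$ is unimodular. Put $\fg=L\otimes F$. For a lattice $\Lambda$ in a non-degenerate subspace of $\fg$, put $s(\Lambda)=-\frac12\val(\disc\Lambda)$. If $\Lambda'\subset\Lambda$ span the same subspace, then $\Lambda/\Lambda'$ has length $s(\Lambda)-s(\Lambda')$.

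Let $\theta$ be an automorphism of $\fg$ with separable minimal polynomial. Then $\fg$ is the orthogonal sum of $\fh=\ker(1-\theta)$ and $\fm=(1-\theta)\fg$. Put
\[
D(\theta)=\det(1-\theta\mid\fm),\qquad\lambda(\theta)=s(L+\theta L),
\]
\[
M_0=(1-\theta)L\ \subset\ M_1=(L+\theta L)\cap\fm .
\]
For $u\in M_1$, choose $\xi\in\fg$ with $u=(1-\theta)\xi$ and $a\in L$ with $u-a\in\theta L$. For $u'\in M_1$, put
\[
\Omega(u,u')=\langle\xi-a,u'\rangle\in F/\cO .
\]
\end{notation}

\begin{lemma}\label{Lpairing}
The map $\Omega$ is a well-defined perfect pairing on $M_1/M_0$, and
\[
s(M_0)+s(M_1)=\lambda(\theta)-\val D(\theta).
\]
\end{lemma}

\begin{proof}
The elements of $\fg$ that pair integrally with $M_1$ form the module $(L\cap\theta L)+\fh$. Since $\xi$ is unique modulo $\fh$ and $a$ is unique modulo $L\cap\theta L$, the pairing is well defined. If $\Omega(u,\cdot)=0$, then $\xi\in L+\fh$, so $u\in M_0$. Conversely, if $u\in M_0$, we may take $a=\xi\in L$.

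Next, $\xi-a\equiv\xi\bmod L$ and $\xi-a\equiv\theta\xi\bmod\theta L$. For $\eta\in L$, this gives
\[
\langle\xi-a,(1-\theta)\eta\rangle\equiv\langle\xi,\eta\rangle-\langle\theta\xi,\theta\eta\rangle=0 .
\]
So $\Omega$ descends to the module $M_1/M_0$, which has finite length, and its left kernel there is zero.

Let $\pr_\fh$ and $\pr_\fm$ be the two projections. Since $\pr_\fh(L+\theta L)=\pr_\fh L$, we have $s(M_1)=\lambda(\theta)-s(\pr_\fh L)$. Since $M_0=(1-\theta)\pr_\fm L$, we have $s(M_0)=s(\pr_\fm L)-\val D(\theta)$. Finally $s(\pr_\fh L)=-s(L\cap\fm)=s(\pr_\fm L)$, because $s(L)=0$ and $\pr_\fm L$ is dual to $L\cap\fm$.
\end{proof}

\subsection{A cocycle on the building}

For the rest of this section, $k$ is algebraically closed of characteristic $0$, $F=k((t))$, and $L=\fg_0\otimes k[[t]]$ for a split semisimple Lie algebra $\fg_0$ over $\QQ$. A derivation $\partial$ of $k$ acts on $F$ and $\fg$ coefficientwise. For a parahoric subalgebra $\fp\subset\fg$, put
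\[
Z_\partial(\fp)=\{z\in\fg\mid(\partial-\ad z)\fp\subset\fp\}.
\]
For $g\in\Aut(\fg)$, we have $\partial(g)g^{-1}=\ad z_g$ for some $z_g\in\fg$, and $g(\partial-\ad z)g^{-1}=\partial-\ad(z_g+gz)$. Therefore
\begin{equation}\label{Etransport}
Z_\partial(g\fp)=z_g+gZ_\partial(\fp).
\end{equation}
The parahoric subalgebras in the standard apartment are stable under $\partial$, and each is its own normalizer. By \eqref{Etransport}, each $Z_\partial(\fp)$ is thus a coset of $\fp$, and the cosets belonging to any one apartment have a common element. Note also that $\langle\fp,\fp\rangle\subset\cO$, since $\ad\fp$ preserves the lattice $\fp$.

\begin{lemma}\label{Lcocycle}
Let $\partial,\partial'$ be derivations of $k$, and let $\fp_i$ be parahoric subalgebras indexed by $i\in\ZZ/n\ZZ$. Let $z_i\in Z_\partial(\fp_i)\cap Z_\partial(\fp_{i+1})$ and $z_i'\in Z_{\partial'}(\fp_i)$. Then
\[
\sum_i\langle z_i,\,z'_i-z'_{i+1}\rangle\in\cO .
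\]
\end{lemma}

\begin{proof}
Any two parahoric subalgebras lie in a common apartment, so $z'_i-z'_{i+1}\in\fp_i+\fp_{i+1}$. This pairs integrally with $\fp_i\cap\fp_{i+1}$, so modulo $\cO$ each term is independent of the choice of $z_i$. Adding $e\in\fp_i$ to $z'_i$ changes the sum by $\langle z_i-z_{i-1},e\rangle\in\cO$.

We may therefore fix one $z'_\fp\in Z_{\partial'}(\fp)$ for each $\fp$. Define $c(\fp,\fq)=\langle z,z'_\fp-z'_\fq\rangle\in F/\cO$, for any $z\in Z_\partial(\fp)\cap Z_\partial(\fq)$. Inside one apartment a single $z$ serves for all pairs, and so
\begin{equation}\label{Ecocycle}
c(\fp,\fq)+c(\fq,\mathfrak r)=c(\fp,\mathfrak r).
\end{equation}
The parahoric subalgebras are the vertices of the barycentric subdivision of the building. By \eqref{Ecocycle}, the restriction of $c$ to its edges is a simplicial $1$-cocycle. The building is contractible, so on edges $c(\fp,\fq)=f(\fp)-f(\fq)$ for some function $f$. Joining any $\fp$ and $\fq$ by an edge path in a common apartment, \eqref{Ecocycle} gives the same formula for all pairs. The sum now telescopes.
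\end{proof}

\subsection{Isotropy}

Let $k_0\subset k$ be an algebraically closed subfield. Suppose $P(\theta)=0$ for a separable polynomial $P$ over $k_0((t))$. For a derivation $\partial$ of $k/k_0$, define $u_\partial\in\fg$ by $\partial(\theta)\theta^{-1}=\ad u_\partial$.

\begin{proposition}\label{Pisotropy}
For all derivations $\partial,\partial'$ of $k/k_0$, we have $u_\partial\in M_1$ and $\Omega(u_\partial,u_{\partial'})=0$.
\end{proposition}

\begin{proof}
Both claims can be checked after replacing $t$ by a root $t^{1/e}$. The automorphisms killed by $P$ form finitely many geometric conjugacy classes, and each class has a point over a finite extension of $k_0((t))$. So we may assume $\theta=g\theta_0g^{-1}$, with $g\in\Aut(\fg)$ and $\theta_0$ defined over $k_0((t))$.

Write $\partial(g)g^{-1}=\ad\xi$ and $u=u_\partial$. Define $\xi'$ and $u'$ likewise from $\partial'$. Then $u=(1-\theta)\xi$ and $u'=(1-\theta)\xi'$. By \eqref{Etransport}, the map $z\mapsto u+\theta z$ takes $Z_\partial(\fq)$ to $Z_\partial(\theta\fq)$ for every $\fq$. It fixes $\xi$. In particular $Z_\partial(L)=L$ and $Z_\partial(\theta L)=u+\theta L$. These two cosets have a common element $a$, which shows that $u\in M_1$.

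Put $\fp=gL$, so that $\xi\in Z_\partial(\fp)\cap Z_\partial(\theta\fp)$, and choose $w\in Z_\partial(\fp)\cap Z_\partial(L)$. Apply Lemma~\ref{Lcocycle} with
\[
(\fp_i)=(\fp,\ L,\ \theta L,\ \theta\fp),\qquad(z_i)=(w,\ a,\ u+\theta w,\ \xi),\qquad(z_i')=(\xi',\ 0,\ u',\ \xi').
\]
Since $u'-\xi'=-\theta\xi'$, we obtain modulo $\cO$
\[
0\equiv\langle w,\xi'\rangle-\langle a,u'\rangle-\langle u+\theta w,\theta\xi'\rangle=-\langle a,u'\rangle-\langle u,\theta\xi'\rangle .
\]
Finally $\langle u,\theta\xi'\rangle=\langle\xi,\theta\xi'\rangle-\langle\xi,\xi'\rangle=-\langle\xi,u'\rangle$. Hence $\langle\xi-a,u'\rangle\equiv0$.
\end{proof}

For an integer $N$, and over any $F$ as in Notation~\ref{Nlocal}, put
\[
\Lambda_N(\theta)=\{u\in\fm\mid(\ad u)\theta\in t^N\End L\}.
\]

\begin{corollary}\label{Cdimension}
Suppose $\Lambda_N(\theta)\subset M_0$. Then the coefficients of $\theta\bmod t^N\End L$ have transcendence degree over $k_0$ at most
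\[
\tfrac12\bigl(\lambda(\theta)-\val D(\theta)\bigr)-s(\Lambda_N(\theta)).
\]
\end{corollary}

\begin{proof}
The vectors $u_\partial$ form a $k$-subspace $T\subset M_1$. In characteristic $0$, the transcendence degree is the dimension of the space of all $\partial(\theta)\bmod t^N$. This is the dimension of the image of $T$ in $M_1/\Lambda_N(\theta)$.

The coefficient of $t^{-1}$ in $\Omega$ is a non-degenerate $k$-bilinear form on $M_1/M_0$, and it vanishes on the image of $T$. That image therefore has dimension at most $\frac12(s(M_1)-s(M_0))$. Add the dimension $s(M_0)-s(\Lambda_N(\theta))$ of $M_0/\Lambda_N(\theta)$, and apply Lemma~\ref{Lpairing}.
\end{proof}

\section{Uniform bounds for orbital integrals}\label{Sorbital}

In this section, we convert the dimension bound into a bound for $p$-adic volumes.

\subsection{Measures}\label{Smeasures}

A non-degenerate quadratic space over a local field has a Haar measure in which the lattice, or parallelepiped, on a basis $e_i$ has volume $|\det\langle e_i,e_j\rangle|^{1/2}$. We give groups the Haar measures induced in this way from their Lie algebras. For a group over $\QQ$ with a rational invariant form, these local measures differ from those of a gauge form by factors whose product is $1$.

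Take $F=\QQ_p$ in Notation~\ref{Nlocal}, and fix $m\geq0$. Let $P\in p^{-m}\ZZ_p[T]$ be monic and separable, of degree at most $\dim\fg+1$, with $P(1)=0$. Put $n(P)=|\val(\disc P)|$ and
\[
\cZ_P=\{\theta\in\Aut(\fg)\mid P(\theta)=0,\ \lambda(\theta)\leq m\}.
\]
This is a compact $p$-adic manifold. Its tangent space at $\theta$ is identified with $\fm$ by $u\mapsto(\ad u)\theta$, which defines a measure $d\theta$.

\subsection{The main estimate}

\begin{proposition}\label{Pvolume}
There is a constant $C$, depending only on $\dim\fg$ and $m$, such that for $p\geq C$
\[
\int_{\cZ_P}|D(\theta)|^{-1/2}\,d\theta\ \leq\ C\,(1+n(P))^C\,p^{m/2}.
\]
\end{proposition}

\begin{proof}
In the first two steps we fix $n=n(P)$ and allow constants to depend on it.

{\bf Step 1: reduction to counting balls.}
For $\theta\in\cZ_P$, the operators $\theta^{\pm1}$, $\pr_\fh$ and $(1-\theta)^{-1}\pr_\fm$ have bounded denominators. Indeed, the last two are polynomials in $\theta$ whose coefficients are controlled by $m$ and $n$. So we can fix $N$, independent of $p$, such that $\Lambda_N(\theta)\subset M_0$. The same holds over $\FF_p((t))$ and $k((t))$.

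Consider the map
\[
(\xi,\eta)\longmapsto e^{\ad\xi}\,e^{\ad\eta}\,\theta\,e^{-\ad\xi},\qquad\xi\in\fm,\ \eta\in\fh .
\]
Its derivative at the origin is $(\xi,\eta)\mapsto\ad((1-\theta)\xi+\eta)\,\theta$. This derivative and its inverse have bounded denominators. Enlarge $N$ by a bounded amount. By the inverse function theorem, the map then takes the lattice on which the derivative lies in $p^N\End L$ bijectively onto $\Aut(\fg)\cap(\theta+p^N\End L)$.

The element $e^{\ad\eta}\theta$ commutes with $\theta$, and it is closer to $\theta$ than the roots of $P$ are to each other. So it is killed by $P$ only if $\eta=0$. Thus $\cZ_P$ meets the ball $\theta+p^N\End L$ in a set of measure $p^{s(\Lambda_N(\theta))}$, on which $D$ is constant.

The pair $(s,v)=(s(\Lambda_N(\theta)),\val D(\theta))$ takes boundedly many values. Let $Y$ be the set of classes modulo $p^N\End L$ of the elements of $\cZ_P$ with a given pair $(s,v)$. It suffices to show, for large $p$, that
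\begin{equation}\label{Ecount}
\#Y\ll p^{e},\qquad e=\tfrac12(m-v)-s .
\end{equation}

{\bf Step 2: proof of \eqref{Ecount}.}
Up to a fixed power of $p$, the number $\#Y$ is the volume of a union of balls in $\End\fg$. This union is definable in the Denef--Pas language, with $P$ and the structure constants of $L$ as parameters. By the transfer principle of \cite{CGH}, an inequality between motivic functions which holds over $\FF_p((t))$ also holds over $\QQ_p$, for large $p$ and up to a constant factor. So we may take $F=\FF_p((t))$. For large $p$, the algebra $L$ is then constant, and over $\overline\FF_p$ it is one of finitely many Chevalley algebras.

Suppose that $\#Y_j/p_j^e\to\infty$ for a sequence of data with $p_j\to\infty$, all of the same type. Let $k$ be a non-principal ultraproduct of the fields $\overline\FF_{p_j}$. Taking limits of the coefficients of the $P_j$ gives a polynomial $P$ over $k((t))$. It is separable because $n$ is fixed, and it is defined over $k_0((t))$ for a countable algebraically closed subfield $k_0$.

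A variety of dimension at most $e$ and of bounded degree contains $O(p^e)$ points of any $\FF_p$-form of the ambient vector space. So the ultraproduct of the $Y_j$ lies in no $k_0$-variety of dimension at most $e$. There are countably many such varieties. By countable saturation, some point of the ultraproduct avoids them all, and so has transcendence degree greater than $e$ over $k_0$.

Lift this point to a sequence $\theta_j\in\cZ_{P_j}$, and let $\theta$ be the coefficientwise limit. Then $\theta$ is an automorphism over $k((t))$ with $P(\theta)=0$. It satisfies $\lambda(\theta)\leq m$ and has the same pair $(s,v)$, since these invariants depend on boundedly many coefficients. This contradicts Corollary~\ref{Cdimension}.

{\bf Step 3: dependence on $n$.}
Let $f$ be the integral divided by $p^{m/2}$. We have shown that for each $n$ there is $C_n$ such that $f\leq C_n$ when $n(P)=n$ and $p\geq C_n$. Step 1 also shows that $f$ is bounded when $p$ and $n$ are fixed.

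Separating half-integral powers of $p$, write $f=f_0+p^{1/2}f_1$. By \cite{CL1,CL2}, each $f_i$ is a formally non-negative motivic function of the parameters. Cluckers, Glazer and Hendel \cite{CGlH} prove that the supremum of such a function over valued-field variables, where finite, agrees up to a constant factor with another such function, for large $p$. Let $g(p,n)$ be the function obtained in this way from the supremum of $f_i$ over $n(P)=n$.

For large $n$ in each residue class to a suitable modulus, $g$ has the form
\[
g(p,n)=\sum_h\#W_h(\FF_p)\,a_h(p,n),\qquad a_h(p,n)=\sum_\alpha p^{\alpha n}Q_{h,\alpha}(p,n)\geq0 .
\]
The sums are finite, the $W_h$ are definable sets, $\alpha\in\QQ$, and $Q_{h,\alpha}$ is a polynomial in $n$ whose coefficients are rational in a root of $p$. Discard those $h$ for which $W_h(\FF_p)$ is empty for all large $p$. Since $g(p,n)$ is bounded in $p$ for each $n$, no positive $\alpha$ occurs.

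Fix a large $n'$ in the residue class. Comparing degrees in $p$ gives $a_h(p,n)\ll n^{O(1)}a_h(p,n')$ for $n\geq n'$ and $p$ large. Hence $g(p,n)\ll n^{O(1)}g(p,n')$. The proposition now follows from Step 2, applied to finitely many values of $n$.
\end{proof}

\begin{corollary}\label{Corbital}
Let $\mathbf G=\Aut(\fg)^\circ$. Let $\theta\in\Aut(\fg)$ be semisimple, with connected centralizer $H\subset\mathbf G$. Let $P_\theta$ be the monic separable polynomial whose roots are $1$ and the eigenvalues of $\theta$. Then, for $p\geq C$,
\[
\vol\{g\in H(\QQ_p)\backslash\mathbf G(\QQ_p)\mid\lambda(g^{-1}\theta g)\leq m\}\ \ll\ (1+n(P_\theta))^C\,|D(\theta)|^{-1/2}\,p^{m/2}.
\]
\end{corollary}

\begin{proof}
If the set is non-empty, then $p^mP_\theta$ is integral. The map $g\mapsto g^{-1}\theta g$ takes the set to $\cZ_{P_\theta}$. Its Jacobian is $|D(\theta)|$, and its fibers are bounded by the number of components of the centralizer.
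\end{proof}

\section{Points with a given Frobenius class}

This section proves the analogue of the class number bound (i).

\begin{proposition}\label{Pisogeny}
Let $c$ be a conjugacy class in $\bar G(\overline\QQ)$. Then $O(q^{d/2+\epsilon})$ points of $\cS(\FF_q)$ have Frobenius class $c$, uniformly in $c$.
\end{proposition}

\begin{proof}
Let $\gamma$ be as in \eqref{Efixed}, with class $c$. Its image in $G/G^{\rm der}$ has prescribed absolute values at all places, so it takes boundedly many values. We may therefore fix the class of $\gamma$ in $G(\overline\QQ)$.

Choose a bounded integer $e$, divisible by the index of a small normal subgroup of $U$, such that the eigenvalues of $\gamma^e$ in a faithful representation generate a torsion-free group. Then all powers of $\gamma^e$ have the same centralizer, which is connected, and $\gamma^e$ gives the Kottwitz triple of the isogeny class.

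We let $\gamma$ act on $\Lie\bar G$. The numbers $D(\gamma)$ and $\Delta=\disc P_\gamma\cdot\disc P_{\gamma^e}$ are non-zero rationals of height $q^{O(1)}$. Call a prime \emph{exceptional} if it lies in $\Sigma\cup\{p\}$ or divides $\Delta$. By the divisor bound, for each constant $C$,
\begin{equation}\label{Edivisor}
\prod_{\ell\text{ exceptional}}C\,(1+|\val_\ell\Delta|)^C\ll q^\epsilon .
\end{equation}
At the other primes we use \cite[7.1, 7.3]{Kot86}. Suppose a semisimple element of a hyperspecial subgroup has $1-\alpha(\gamma)$ zero or a unit for each root $\alpha$. Then its connected centralizer extends to a reductive group over $\ZZ_\ell$. Its stable conjugates in the subgroup are conjugate to it. The cosets of the subgroup which it fixes form one orbit under the connected centralizer.

{\bf Step 1: there are $O(q^\epsilon)$ isogeny classes to consider.}
The stable class of $\gamma_0$ is determined, since its centralizer is connected. The conjugacy class of $\gamma_\ell$ is determined if $\ell$ is not exceptional. At each exceptional prime, the possibilities for $\gamma_\ell$ or $\delta$ are bounded by $\#H^1(\QQ_\ell,I)$. Apply \eqref{Edivisor} and the last part of Theorem~\ref{TKisin}.

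{\bf Step 2: in each, there are $O(q^\epsilon)$ choices of $\gamma$ up to $I(\QQ)$-conjugacy.}
There are boundedly many choices up to $I(\overline\QQ)$-conjugacy. Fix one element $\gamma$, with centralizer $I_\gamma$, and put $\tilde H=I_\gamma^\circ$. The group $A=I_\gamma/\tilde H$ is a subgroup of the fixed Galois module $\ker(G^{\rm sc}\to G)$. Another choice $\gamma'$ in the same geometric class gives an element of $H^1(\QQ,I_\gamma)$.

At a non-exceptional $\ell$, both elements are $G(\QQ_\ell)$-conjugate into $G(\ZZ_\ell)$. These conjugates lie in maximal tori over $\ZZ_\ell$, so they become conjugate over an unramified extension. Thus the image of $\gamma'$ in $H^1(\QQ,A)$ is unramified at $\ell$. By \eqref{Edivisor}, there are $O(q^\epsilon)$ possible images.

Elements with the same image are stably conjugate. Taking one of them as $\gamma$, the others come from $H^1(\QQ,\tilde H)$. They are conjugate to $\gamma$ at each non-exceptional $\ell$, and there $I_\gamma(\QQ_\ell)\to A(\QQ_\ell)$ is surjective by Lang's theorem. So their classes are trivial in $H^1(\QQ_\ell,\tilde H)$. By \eqref{Edivisor} and the bound for $\ker^1(\QQ,\tilde H)$, there are $O(q^\epsilon)$ of them.

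{\bf Step 3: passage to the adjoint group.}
Fix $\gamma$, and let $\cF$ be the set of solutions $(x,gU^p)$ of \eqref{Efixed}. It remains to bound $\#(\tilde H(\QQ)\backslash\cF)$. Put $H=\tilde H/Z$, and define $\bar\cF$ in the same way as $\cF$, using $\bar G$ and $\bar U$. We claim that
\[
\tilde H(\QQ)\backslash\cF\longrightarrow H(\QQ)\backslash\bar\cF
\]
has bounded fibers.

Suppose $h\in H(\QQ)$ takes the image of one point of $\cF$ to the image of another. For $\ell\notin\Sigma\cup\{p\}$, the element $h$ lies in the product of $\bar U_\ell$ and the image of $G(\QQ_\ell)$. So the class of $h$ in $H^1(\QQ,Z)$ comes from $H^1(\ZZ_\ell,Z)$ at all these $\ell$. The number of such classes is at most $\#H^1(\ZZ[1/\Sigma],Z)\cdot\#H^1(\QQ_p,Z)$, which is bounded. Points which give the same class are $\tilde H(\QQ)$-equivalent to points with the same image in $\bar\cF$. Such points differ by an element of $Z(\bA_f)$. The group $Z(\QQ)\backslash Z(\bA_f)/(U\cap Z(\bA_f))$ is finite, and the claim follows.

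{\bf Step 4: the mass.}
The Killing form of $\Lie\bar G$ induces a rational invariant form on $\Lie H$, and hence measures $dh_v$ as in Section~\ref{Smeasures}. The group $H(\RR)$ is compact, and its volume takes finitely many values. Let $\chi$ be the Galois representation on $X^*(H)\otimes\QQ$. It has no trivial constituent.

Give $H(\bA_f)$ the measure $\prod_\ell L_\ell(1,\chi)\,dh_\ell$. Stabilizers in $H(\QQ)$ are finite, so of bounded order. Therefore
\begin{equation}\label{Emass}
\#(H(\QQ)\backslash\bar\cF)\ll\frac{\tau(H)L(1,\chi)}{\vol H(\RR)}\prod_\ell\frac{O_\ell}{L_\ell(1,\chi)},\qquad O_\ell=\sum_{z\in H(\QQ_\ell)\backslash\bar\cF_\ell}\frac1{\vol H(\QQ_\ell)_z},
\end{equation}
where $\bar\cF_\ell$ is the factor of $\bar\cF$ at $\ell$ and $H(\QQ_\ell)_z$ is the stabilizer of $z$. The splitting field of $\chi$ has bounded degree and is unramified outside the exceptional primes. Artin induction and the Brauer--Siegel theorem give $L(1,\chi)\ll q^\epsilon$. We now bound the local factors.

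If $\ell$ is not exceptional, there is one orbit, and its stabilizer has volume $\#H(\FF_\ell)/\ell^{\dim H}$. The factor at $\ell$ in \eqref{Emass} is then $1+O(\ell^{-2})$.

If $\ell\neq p$ is exceptional, then $O_\ell$ is the orbital integral of the characteristic function of $\bar U_\ell$, divided by $\vol\bar U_\ell$. We have
\[
O_\ell\ll(1+|\val_\ell\Delta|)^C\,|D(\gamma)|_\ell^{-1/2}.
\]
For large $\ell$, this is Corollary~\ref{Corbital} with $m=0$. For each of the finitely many remaining $\ell$, it is Kottwitz's theorem that $|D|^{1/2}$ times the orbital integral of a fixed test function is bounded on all semisimple elements \cite[Appendix A]{ShTe}. The normalization of measures does not matter there, as there are finitely many connected centralizers up to conjugacy.

At $p$, use \eqref{Enorm}. Regard $L=\Lie\bar G\otimes\ZZ_q$ as a Lie algebra over $\ZZ_p$, and let $\theta=\mathrm{Ad}(\delta)\circ\sigma$. Then $\mathbf G(\QQ_p)=\bar G(\QQ_q)$, and the connected centralizer of $\theta$ is $H_{\QQ_p}$. The two forms on its Lie algebra differ by the unit $r$. The set $\bar\cF_p$ lies in $\bar G(\QQ_q)/\bar G(\ZZ_q)$, and each of its elements $g$ satisfies $\lambda(g^{-1}\theta g)=rd$.

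The characteristic polynomial of $\theta$ is that of $\gamma$ evaluated at $T^r$. So $D(\theta)=r^{\dim H}D(\gamma)$, and $n(P_\theta)$ is bounded because $\disc P_\theta$ has height $q^{O(1)}$. We may assume $p$ is large. Corollary~\ref{Corbital} gives
\[
O_p\ll|D(\gamma)|_p^{-1/2}\,q^{d/2}.
\]

By the product formula, $\prod_\ell|D(\gamma)|_\ell^{-1/2}=|D(\gamma)|_\infty^{1/2}$. This is bounded, since the eigenvalues of $\gamma$ have absolute value $1$. By \eqref{Edivisor}, the right side of \eqref{Emass} is $O(q^{d/2+\epsilon})$.
\end{proof}

\section{Counting Frobenius classes}

We now prove the analogue of (ii).

\begin{proposition}\label{Pclasses}
The points of $\cS^{\leq\nu}(\FF_q)$ have $O(q^{d/2}p^{-\kappa_r(\nu)})$ Frobenius classes in total.
\end{proposition}

\begin{proof}
Let $Z^{\rm sc}$ be the center of $G^{\rm sc}$. The cover $G^{\rm sc}\to\bar G$ induces a central isogeny onto $I/Z$, defined over $\QQ$, with kernel $Z^{\rm sc}$. Lift $\gamma$ to a $\overline\QQ$-point $\tilde\gamma$ of this cover. The cocycle $\tau\mapsto\tau(\tilde\gamma)\tilde\gamma^{-1}$ takes values in $Z^{\rm sc}$. It is unramified at each $\ell\notin\Sigma\cup\{p\}$, since $\gamma$ is conjugate into $\bar G(\ZZ_\ell)$. There are boundedly many such cocycles, so we fix one.

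Let $a_i$ be the trace of $\tilde\gamma^{-1}$ on the representation $V_i$ of highest weight $\omega_i$. The numbers $a_i$ determine the class of $\gamma$. They are bounded at the infinite places and integral away from $p$. For $\tau\in\Gal(\overline\QQ/\QQ)$,
\begin{equation}\label{EGalois}
\tau(a_i)=\zeta_{\tau,i}\,a_{\tau i},
\end{equation}
where the root of unity $\zeta_{\tau,i}$ depends only on the cocycle. So it suffices to count the values of one $a_i$ in each orbit $O$.

By \eqref{Enorm}, the eigenvalues of $\tilde\gamma$ on $V_i$ have $p$-adic valuation at most $r\langle\omega_i,\nu\rangle$. Thus $\val_pa_i\geq-r\langle\omega_i,\nu\rangle$.

The map $G^{\rm sc}(\breve\ZZ_p)\to\bar G(\breve\ZZ_p)$ is surjective, and all weights of $V_i$ are congruent to $\omega_i$ modulo the root lattice. By \eqref{Enorm} again, $\tilde\gamma$ acts on $V_i$, up to conjugation and a root of unity, as $p^{\,r\langle\omega_i,\bar\mu\rangle}$ times a matrix over $\breve\QQ_p$. Hence $\val_pa_i\in-r\langle\omega_i,\bar\mu\rangle+\ZZ$ if $a_i\neq0$. Together, these two facts give
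\[
\val_pa_i\geq-e_i,\qquad e_i=r\langle\omega_i,\bar\mu\rangle-\bigl\lceil r\langle\omega_i,\bar\mu-\nu\rangle\bigr\rceil .
\]

Fix $i\in O$, and let $E_i$ be the field of definition of $\omega_i$. If some non-zero value $a$ of $a_i$ occurs, then \eqref{EGalois} shows that every value is $ya$ with $y\in E_i$. The embeddings of $E_i$ in $\overline\QQ_p$ correspond to the elements of $O$. The bounds above thus take the form $|y|_w\leq R_w$ at the places $w$ of $E_i$, with normalized absolute values. By the product formula for $a$, we have $\prod_wR_w\ll p^{\sum_{j\in O}e_j}$. The number of such $y$ is $O(1+\prod_wR_w)$.

Multiplying over the orbits and using \eqref{Erho}, the number of classes is
\[
\ll\prod_Op^{\max\{0,\,\sum_{j\in O}e_j\}}=q^{d/2}p^{-\kappa_r(\nu)} .\qedhere
\]
\end{proof}

\section{Basic points over $\FF_p$ and $\FF_{p^2}$}

In this section, we show that the exponent $d/2$ is attained, and that a torsion-free level removes the basic points over the prime field.

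\begin{proposition}\label{Plower}
There is a Galois number field $M$ with the following property. If $p$ is large and its Frobenius class in $\Gal(M/\QQ)$ is that of complex conjugation, then $\cS$ has $\gg p^d$ basic points over $\FF_{p^2}$.
\end{proposition}

\begin{proof}
Choose $N$ such that $U$ contains the scalars in $\hat\ZZ^\times$ which are $1$ modulo $N$. Let $M$ contain $E$, a splitting field of $G$, and the $N$-th roots of unity. Then $p\equiv-1\bmod N$, so the scalar $-p$ lies in $U^p$.

The quotient of $G_\RR$ by the scalars has a compact inner form. So $\sigma$ acts on the based root datum as $-w_0$, modulo scalars. Hence $G_{\ZZ_p}$ has a maximal torus, split over $\ZZ_{p^2}$, on whose cocharacters $\sigma$ acts as $-1$ modulo scalars. Conjugate $\mu$ into this torus and put $b=\mu(p)$. Then $b\sigma(b)$ is a scalar $p^a$, so $b$ is basic. The trivial coset $x_0$ lies in $X(b)$.

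The basic locus is non-empty \cite{KMS}. For a basic isogeny class, $I$ is an inner form of $G$, with $I(\bA_f^p)=G(\bA_f^p)$ and with $I(\QQ_p)$ the $\sigma$-centralizer of $b$. Let $U'_p\subset I(\QQ_p)$ be the stabilizer of $x_0$. By Theorem~\ref{TKisin}, the basic locus contains the set
\begin{equation}\label{Eset}
I(\QQ)\backslash I(\bA_f)/U'_pU^p .
\end{equation}
The map $\Phi=(b\sigma)^2=p^a\sigma^2$ acts on $I(\QQ_p)x_0$ as the scalar $(-p)^a$. This scalar lies in both $I(\QQ)$ and $U^p$. So all points of \eqref{Eset} are defined over $\FF_{p^2}$.

Normalize measures by a fixed non-degenerate invariant form on $\Lie G$. We have $\tau(I)=\tau(G)$ by \cite{Kot88}, and the local factors of the mass of \eqref{Eset} away from $p$ do not depend on $p$. So this set has $\gg1/\vol U'_p$ elements.

Put $L=\Lie G\otimes\ZZ_{p^2}$. Since $\mu$ is minuscule, $U'_p$ is parahoric, and its Lie algebra is a $\ZZ_p$-form of $L\cap\mathrm{Ad}(b)L$. This lattice has colength $d$ in the unimodular lattice $L$. Hence $\vol U'_p\ll p^{-d}$.
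\end{proof}

\begin{lemma}\label{Lnone}
If the level is torsion-free, then $\cS(\FF_p)$ contains no basic point for large $p$.
\end{lemma}

\begin{proof}
For a basic point, the eigenvalues of $\gamma$ on $\Lie\bar G$ have absolute value $1$ at every place. So the image of $\gamma$ in $\bar G$ has finite order. By \eqref{Efixed} and the hypothesis, this image is trivial. For $r=1$ this contradicts \eqref{Enorm}, since $\mu$ is not central.
\end{proof}

\section{Proof of the main theorem}

We keep Notation~\ref{Nmain}.

\begin{theorem}\label{Tmain}
Let $\epsilon>0$. For all $p\notin\Sigma$, all $q=p^r$ with $r\leq r_0$, and all Newton cocharacters $\nu$,
\[
\#\cS^{\leq\nu}(\FF_q)\ \ll\ q^{d+\epsilon}\,p^{-\kappa_r(\nu)} .
\]
\end{theorem}

\begin{proof}
Multiply the bounds of Propositions~\ref{Pisogeny} and~\ref{Pclasses}.
\end{proof}

The implied constant is ineffective, because of the use of the Brauer--Siegel theorem.

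\begin{proof}[Proof of Theorem~\ref{TSiegel}]
The first claim follows from Theorem~\ref{Tmain}, Example~\ref{ESiegel} and the Lang--Weil estimate for $\#\cA_g(\FF_p)$. If the $p$-rank is at most $g-2$, then $\xi(g-1)$ and $\xi(g)$ are positive. So $\kappa(\xi)\geq3/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tintro}]
Take $r_0\geq[K:\QQ]$. The number of Newton strata is bounded. So parts (1) and (3) follow from Theorem~\ref{Tmain} and Lemma~\ref{Lexponent}.

For (2), enlarge the field $M$ of Proposition~\ref{Plower} so that it contains $K$. The primes $p$ of that proposition have positive density. Since $K$ has a complex place, each lies below a prime $\fq$ of $K$ of degree two, and $\delta^{\bas}_\fq\gg p^{-d}=(N\fq)^{-d/2}$. For $d=1$, the sum over these $\fq$ diverges.

Suppose $d\geq2$ and the level is torsion-free. By Lemma~\ref{Lnone}, almost all primes of degree one contribute nothing. By (1), each of the other primes contributes $O(p^{-2+\epsilon})$. So the sum converges.
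\end{proof}

Finally, we interpret these densities as averages. Let $W$ be a non-empty open subset of affine $n$-space over $K$. Let $\varphi\colon W\to\Sh_K$ be a morphism whose non-empty fibers have dimension $n-d$. Spread out $W$ and $\varphi$ away from finitely many primes, which we ignore. Call $\fq$ \emph{good} for $w\in\cO_K^n$ if $w\bmod\fq$ lies in $W$. We average over the points $w\in\cO_K^n\cap W$ whose coordinates in a fixed $\ZZ$-basis have absolute value at most $B$.

\begin{corollary}\label{Caverage}
Let $2\leq z\leq x\leq B$, with $B$ large.
\begin{enumerate}
\item If $d\geq3$, the average number of good basic primes with $z<N\fq\leq x$ is $O(z^{1-d/2+\epsilon})$.
\item If $\Sh$ has no curve factor, the average number of good primes with $N\fq\leq x$ that are not $\mu$-ordinary is $O(x^\epsilon)$.
\item If $\Sh=\cA_g$ with $g\geq2$ and $K=\QQ$, the average number of good primes $z<p\leq x$ of $p$-rank at most $g-2$ is $O(z^{-1/2+\epsilon})$.
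\end{enumerate}
\end{corollary}

\begin{proof}
Since $N\fq\leq B$, each residue class modulo $\fq$ contains a proportion $O((N\fq)^{-n})$ of the points $w$. Each fiber of $\varphi$ has $O((N\fq)^{n-d})$ points over the residue field. So the proportion of $w$ for which $\fq$ is good and basic is $O(\delta^{\bas}_\fq)$, and likewise for the other loci. Sum over $\fq$, using Theorems~\ref{TSiegel} and~\ref{Tintro}.
\end{proof}

\begin{remark}
The corollary applies to the curves $y^2=f(x)$ with $\deg f=6$, and to smooth plane quartics. In both families, a positive proportion of the equations of height at most $B$ have no good supersingular prime between a fixed constant and $B$.

By the Torelli theorem and Theorem~\ref{TSiegel}, the supersingular curves form a proportion $O(p^{\,g(g+1)/4-3g+3+\epsilon})$ of the $\FF_p$-points of the moduli space of curves of genus $g$. The sum of these proportions over $p$ converges for $2\leq g\leq9$.
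\end{remark}

\begin{thebibliography}{99}

\bibitem{AAGG} J. Achter, S. A. Altu\u{g}, L. Garcia and J. Gordon, \emph{Counting abelian varieties over finite fields via Frobenius densities}, Algebra Number Theory 17 (2023).

\bibitem{AMM} A. Alekseev, A. Malkin and E. Meinrenken, \emph{Lie group valued moment maps}, J. Differential Geom. 48 (1998).

\bibitem{Chen1} F. Chen, \emph{Infinitely many supersingular primes for some Mumford's abelian fourfolds}, arXiv:2511.06654.

\bibitem{Chen2} F. Chen, \emph{Infinitely many supersingular primes for abelian varieties parametrized by Shimura curves}, arXiv:2612.35850.

\bibitem{Chi} J. Chi, \emph{Geometry of Kottwitz--Viehmann varieties}, J. Inst. Math. Jussieu 21 (2022).

\bibitem{CGlH} R. Cluckers, I. Glazer and Y. Hendel, \emph{A number theoretic characterization of $E$-smooth and (FRS) morphisms: estimates on the number of $\ZZ/p^k\ZZ$-points}, Algebra Number Theory 17 (2023).

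\bibitem{CGH} R. Cluckers, J. Gordon and I. Halupczok, \emph{Transfer principles for bounds of motivic exponential functions}, in Families of automorphic forms and the trace formula, Springer, 2016.

\bibitem{CL1} R. Cluckers and F. Loeser, \emph{Constructible motivic functions and motivic integration}, Invent. Math. 173 (2008).

\bibitem{CL2} R. Cluckers and F. Loeser, \emph{Constructible exponential functions, motivic Fourier transform and transfer principle}, Ann. of Math. 171 (2010).

\bibitem{Elkies1} N. Elkies, \emph{The existence of infinitely many supersingular primes for every elliptic curve over $\QQ$}, Invent. Math. 89 (1987).

\bibitem{Elkies2} N. Elkies, \emph{Supersingular primes for elliptic curves over real number fields}, Compositio Math. 72 (1989).

\bibitem{FM} \'E. Fouvry and M. R. Murty, \emph{On the distribution of supersingular primes}, Canad. J. Math. 48 (1996).

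\bibitem{Gekeler} E.-U. Gekeler, \emph{Frobenius distributions of elliptic curves over finite prime fields}, Int. Math. Res. Not. (2003).

\bibitem{GS} A. Goncharov and L. Shen, \emph{Geometry of canonical bases and mirror symmetry}, Invent. Math. 202 (2015).

\bibitem{Guo} E. Guo, \emph{Infinitely many primes of basic reduction for some abelian sixfolds}, arXiv:2612.51196.

\bibitem{Ihara} Y. Ihara, \emph{Some remarks on the number of rational points of algebraic curves over finite fields}, J. Fac. Sci. Univ. Tokyo 28 (1981).

\bibitem{Kisin} M. Kisin, \emph{Mod $p$ points on Shimura varieties of abelian type}, J. Amer. Math. Soc. 30 (2017).

\bibitem{KMS} M. Kisin, K. Madapusi Pera and S. W. Shin, \emph{Honda--Tate theory for Shimura varieties}, Duke Math. J. 171 (2022).

\bibitem{Kot84} R. Kottwitz, \emph{Stable trace formula: cuspidal tempered terms}, Duke Math. J. 51 (1984).

\bibitem{Kot86} R. Kottwitz, \emph{Stable trace formula: elliptic singular terms}, Math. Ann. 275 (1986).

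\bibitem{Kot88} R. Kottwitz, \emph{Tamagawa numbers}, Ann. of Math. 127 (1988).

\bibitem{LMPT} W. Li, E. Mantovan, R. Pries and Y. Tang, \emph{Infinitely many primes of basic reduction for some abelian fourfolds}, arXiv:2511.05322.

\bibitem{Oort} F. Oort, \emph{Newton polygon strata in the moduli space of abelian varieties}, in Moduli of abelian varieties, Progr. Math. 195, 2001.

\bibitem{Sansuc} J.-J. Sansuc, \emph{Groupe de Brauer et arithm\'etique des groupes alg\'ebriques lin\'eaires sur un corps de nombres}, J. Reine Angew. Math. 327 (1981).

\bibitem{ShTs} A. N. Shankar and J. Tsimerman, \emph{Unlikely intersections in finite characteristic}, Forum Math. Sigma 6 (2018).

\bibitem{ShTe} S. W. Shin and N. Templier, \emph{Sato--Tate theorem for families and low-lying zeros of automorphic $L$-functions}, with Appendix A by R. Kottwitz and Appendix B by R. Cluckers, J. Gordon and I. Halupczok, Invent. Math. 203 (2016).

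\end{thebibliography}

\end{document}
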